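\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Thmint}{Theorem}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ques}[Thm]{Question}
\newcommand{\Cs}{\mbox{${\rm C}^\ast$}}
\newcommand{\Cr}{{\rm C}^\ast_r}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\supp}{\operatorname{supp}}
\begin{document}
\title[Reduced \Cs -algebras and group von Neumann algebras]{The reduced \Cs -algebra of a group does not determine its von Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that two countable groups can have isomorphic reduced ${\rm C}^\ast$-algebras and non-isomorphic von Neumann algebras.
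For one such pair of ICC groups, the first factor is full and the second has property Gamma.
We also construct a continuum of ICC groups, and arbitrarily large finite families of finitely generated ICC groups,
with a common reduced ${\rm C}^\ast$-algebra and pairwise not stably isomorphic factors.
There are metabelian examples as well.
In all these cases the complex group algebras are already isomorphic.
In the positive direction, we prove that a unital property~{\rm (T)} subalgebra of the reduced ${\rm C}^\ast$-algebra
of a group with the Haagerup property is finite dimensional, together with a relative version of this statement.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The von Neumann algebra $L(\Gamma)$ of a discrete group $\Gamma$ is the GNS-closure of the reduced \Cs -algebra $\Cr(\Gamma)$ with respect to the canonical trace.
It is usually regarded as the coarser of the two invariants (see for instance the introduction of \cite{IPV13}).
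However, an isomorphism of \Cs -algebras need not respect the canonical traces, and this leaves a basic problem:
\begin{center}
{\it Does $\Cr(\Gamma)\cong\Cr(\Lambda)$ imply $L(\Gamma)\cong L(\Lambda)$?}
\end{center}
The problem underlies a question of Suzuki.
He showed that the Haagerup property of a \Cs -algebra depends on the faithful trace \cite[Theorem 4.18]{Suz13},
and asked whether $\Cr(\Gamma)$ nevertheless remembers the Haagerup property of $\Gamma$ \cite[Question 7.1]{Suz13}.
Since $L(\Gamma)$ does remember it \cite{Cho83}, a positive solution would answer his question,
along with the same question for every other invariant of $L(\Gamma)$.

The implication holds when $\Cr(\Gamma)$ has a unique trace.
By Breuillard--Kalantar--Kennedy--Ozawa \cite{BKKO17}, this is the case exactly when the amenable radical of $\Gamma$ is trivial.
Rigidity theorems for group factors are transferred to reduced \Cs -algebras in this way, for example in \cite{CI18} and \cite{Dri21}.
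The non-isomorphic free products with isomorphic reduced \Cs -algebras found recently by Curda--Hua--Slutsky \cite{CHS26} also fall under this case.
As far as we know, the general problem has remained open.

We solve it in the negative.
In fact $\Cr(\Gamma)$ does not even remember property Gamma, the invariant with which Murray and von Neumann \cite{MvN43} first distinguished two ${\rm II}_1$ factors.
Let us call two groups {\it twins} if there is a $\ast$-isomorphism between their complex group algebras which is isometric for the reduced norms.
Twins have isomorphic reduced \Cs -algebras and isomorphic full \Cs -algebras.

\begin{Thmint}[Theorem \ref{Thm:Gamma}]\label{Int:Gamma}
There are ICC twins $\Gamma$ and $\Lambda$ such that $L(\Gamma)$ is full and $L(\Lambda)$ has property Gamma.
In particular,
\[\Cr(\Gamma)\cong\Cr(\Lambda)\quad\text{and}\quad L(\Gamma)\not\cong L(\Lambda).\]
\end{Thmint}

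With deformation/rigidity theory we obtain large families and finitely generated examples.

\begin{Thmint}[Theorem \ref{Thm:many}]\label{Int:many}
There are families of ICC groups of the following two kinds,
in which any two members are twins and no two members have stably isomorphic factors.
\begin{enumerate}[\upshape (1)]
\item A family of continuum many countable groups.
\item For each $n$, a family of $n$ finitely generated groups.
\end{enumerate}
\end{Thmint}

All nontrivial amenable ICC groups have the same factor, by Connes's theorem.
Without the ICC condition, the implication fails for amenable groups too.

\begin{Thmint}[Theorem \ref{Thm:met}]\label{Int:met}
There are metabelian twins $\Gamma$ and $\Lambda$ such that the center of $L(\Gamma)$ is atomic and the center of $L(\Lambda)$ is diffuse.
\end{Thmint}

Theorems \ref{Int:Gamma} and \ref{Int:met} come from one compact $G$-space carrying two invariant abelian group structures.
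When the two Haar measures agree, this is a familiar source of isomorphic group factors;
the groups $(\Z/4\Z)\wr G$ and $(\Z/2\Z)^2\wr G$ are the simplest example.
We arrange instead that the two Haar measures have different ergodic decompositions.
Our building blocks are compact modules made of infinitely many copies of a single orbit, shrinking to a set of fixed points.
The copies can be rearranged by equivariant homeomorphisms with no regard to their masses.

In the last part of the paper we return to the Haagerup property.
Suzuki proved that in a \Cs -algebra which has the Haagerup property for some faithful trace,
a subalgebra with relative property~(T) is residually finite dimensional \cite[Theorem 4.7]{Suz13}.
He also showed that it can be infinite dimensional, and that $\Cr(\Z^2\rtimes\SL_2(\Z))$ embeds into such an algebra \cite[Example 4.15, Theorem 4.22]{Suz13}.
Reduced \Cs -algebras of groups with the Haagerup property turn out to be more restrictive.

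\begin{Thmint}[Theorem \ref{Thm:T}, Corollary \ref{Cor:T}]\label{Int:T}
Let $\Gamma$ be a group with the Haagerup property.
\begin{enumerate}[\upshape (1)]
\item Every unital \Cs -subalgebra of $\Cr(\Gamma)$ with property~{\rm (T)} is finite dimensional.
\item If $\Lambda$ has an infinite normal subgroup with relative property~{\rm (T)}, then $\Cr(\Lambda)$ does not embed into $\Cr(\Gamma)$.
\end{enumerate}
\end{Thmint}

This answers Suzuki's question affirmatively for every group containing a group $\Lambda$ as in (2).
We do not settle his question in general; see Section \ref{sec:Q}.

\medskip
\noindent\underbar{\bf Underlying assumptions.}
\begin{itemize}
\item Groups are countable and discrete, unless they are said to be compact or profinite.
\item Compact spaces are metrizable, and a trace means a tracial state.
\item Property~(T) and relative property~(T) for \Cs -algebras are meant in the strong sense of \cite{LN09}, as in \cite{Suz13}.
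\end{itemize}

\noindent\underbar{\bf Notations.}
\begin{itemize}
\item We write $\lambda_g$, $\tau$ and $\|\cdot\|_2$ for the canonical unitaries, the canonical trace and the $L^2$-norm of $L(\Gamma)$.
\item $E_N$ is the trace-preserving conditional expectation onto $N$.
\item $\widehat{X}$ is the Pontryagin dual of $X$, and $\Z_p$ is the ring of $p$-adic integers.
\item $P^{(I)}$ is the group of finitely supported functions from a set $I$ to a group $P$.
If $G$ acts on $I$, then $P\wr_I G:=P^{(I)}\rtimes G$.
\end{itemize}

\section{Preliminaries}

By a {\it profinite $G$-module} we mean a profinite abelian group on which $G$ acts by continuous automorphisms.
It is always equipped with its Haar probability measure.
All our twins are produced by the following observation.

\begin{Lem}\label{Lem:twin}
Let $G$ act on amenable groups $N_1$ and $N_2$.
If there is a $G$-equivariant $\ast$-isomorphism $\CC[N_1]\to\CC[N_2]$, then $N_1\rtimes G$ and $N_2\rtimes G$ are twins.
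In particular, the following hold.
\begin{enumerate}[\upshape (1)]
\item If two profinite $G$-modules $X$ and $Y$ are homeomorphic as $G$-spaces, then $\widehat{X}\rtimes G$ and $\widehat{Y}\rtimes G$ are twins.
\item If $P_1$ and $P_2$ are amenable twins and $I$ is a countable $G$-set, then $P_1\wr_I G$ and $P_2\wr_I G$ are twins.
\end{enumerate}
\end{Lem}
\begin{proof}
By amenability, $\Cr(N_j)$ is the enveloping \Cs -algebra of $\CC[N_j]$.
So the given map extends to an equivariant isomorphism $\Cr(N_1)\to\Cr(N_2)$.
The induced isomorphism of the algebras $\Cr(N_j)\rtimes_r G=\Cr(N_j\rtimes G)$ carries one group algebra onto the other.

For (1), the Fourier transform identifies $\CC[\widehat{X}]$ with the algebra of locally constant functions on $X$.
For (2), $\CC[P_j^{(I)}]$ is the algebraic tensor product of copies of $\CC[P_j]$ indexed by $I$,
and we use the same isomorphism in every coordinate.
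\end{proof}

\begin{Rem}
An infinite amenable normal subgroup cannot be avoided in our examples.
Every trace on $\Cr(\Gamma)$ is supported on the amenable radical \cite{BKKO17}.
If the radical is finite, then any two faithful traces dominate each other up to constants, so $\Cr(\Gamma)$ determines $L(\Gamma)$.
\end{Rem}

We will compute relative commutants as follows.

\begin{Rem}\label{Rem:comm}
Let $\Sigma$ be a subgroup of $\Delta$.
The Fourier coefficients of an element of $L(\Sigma)'\cap L(\Delta)$ are square summable and constant on $\Sigma$-conjugacy classes.
They are therefore supported on the elements of $\Delta$ which commute with a finite index subgroup of $\Sigma$.
\end{Rem}

The rest of this section is needed only in Section \ref{sec:wr}.
We begin with Popa's intertwining theorem.

\begin{Thm}[Popa {\cite[Theorem 2.1, Corollary 2.3]{Pop06b}}]\label{Thm:int}
Let $M=L(\Delta)$, let $p\in M$ be a projection, and let $Q\subset pMp$ and $N\subset M$ be von Neumann subalgebras.
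The following are equivalent.
\begin{enumerate}[\upshape (1)]
\item There are projections $q\in Q$ and $r\in N$, a unital normal $\ast$-homomorphism $\psi\colon qQq\to rNr$,
and a nonzero partial isometry $v\in qMr$ such that $xv=v\psi(x)$ for all $x\in qQq$.
\item No sequence of unitaries $u_n\in Q$ satisfies $\|E_N(au_nb)\|_2\to0$ for all $a,b\in M$.
\end{enumerate}
\end{Thm}
In this case one writes $Q\prec_M N$.

\begin{Rem}\label{Rem:TH}
If $Q$ is a ${\rm II}_1$ factor with property~(T) and $\Sigma\subset\Delta$ has the Haagerup property, then $Q\not\prec_M L(\Sigma)$.
Indeed, otherwise a corner of $Q$ embeds into a corner of $L(\Sigma)$.
It then has both property~(T) and the Haagerup property \cite{Jol02}, which is impossible \cite{CJ85}, \cite{Pop06a}.
\end{Rem}

On $L(P\wr_I G)$, Ioana's tensor length deformation \cite{Ioa07} consists of the trace-preserving unital completely positive maps
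\[\Theta_\rho(\lambda_{ag})=\rho^{|\supp a|}\lambda_{ag}\qquad(a\in P^{(I)},\ g\in G,\ 0<\rho<1).\]
They are $L(G)$-bimodular and converge to the identity pointwise in $\|\cdot\|_2$ as $\rho\to1$.
The next statement is the case $A_0=L(P)$, $N=\CC$ of the cited theorem.

\begin{Thm}[Ioana--Popa--Vaes {\cite[Theorem 4.2]{IPV13}}]\label{Thm:IPV}
Let $G$ act on $I$, and assume that for some $k$ the pointwise stabilizer of any $k$ distinct points is finite.
Put $M=L(P\wr_I G)$.
Let $Q\subset pMp$ be a von Neumann subalgebra, and let $\widetilde{Q}$ be the von Neumann algebra generated by its quasi-normalizer in $pMp$.
Suppose that there are $0<\rho<1$ and $\delta>0$ with $\tau(u^*\Theta_\rho(u))\geq\delta$ for all unitaries $u\in Q$.
Then at least one of the following holds.
\begin{enumerate}[\upshape (1)]
\item $Q\prec_M\CC$.
\item $\widetilde{Q}\prec_M L(P^{(I)}\rtimes\operatorname{Stab}i)$ for some $i\in I$.
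\item There is a nonzero partial isometry $v\in pM$ with $vv^*\in\widetilde{Q}$ and $v^*\widetilde{Q}v\subset L(G)$.
\end{enumerate}
\end{Thm}
About $\widetilde{Q}$ we will use only that $Q\subset\widetilde{Q}\subset pMp$.
The next two lemmas are standard and go back to \cite{Pop06b}. We include their short proofs.

\begin{Lem}\label{Lem:patch}
Let $N\subset M$ be ${\rm II}_1$ factors, $p\in N$ a projection, and $Q\subset pMp$ a ${\rm II}_1$ subfactor.
If a nonzero partial isometry $v\in pM$ satisfies $vv^*\in Q$ and $v^*Qv\subset N$, then $u^*Qu\subset pNp$ for some unitary $u\in pMp$.
\end{Lem}
\begin{proof}
Cutting $v$ by a projection of $Q$, we may assume $\tau(vv^*)=\tau(p)/n$ for an integer $n$. Note that $v^*v\in N$.
Choose partial isometries $a_1,\dots,a_n\in Q$ and $b_1,\dots,b_n\in N$ with
$a_i^*a_i=vv^*$, $b_i^*b_i=v^*v$ and $\sum_ia_ia_i^*=\sum_ib_ib_i^*=p$.
Then take $u=\sum_ia_ivb_i^*$.
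\end{proof}

\begin{Lem}\label{Lem:mix}
Let $\Sigma_0\subset\Sigma\subset\Delta$ be groups.
Assume that for each $g\in\Delta\setminus\Sigma$, the group $\Sigma\cap g\Sigma g^{-1}$ lies in a $\Sigma$-conjugate of $\Sigma_0$.
Let $Q\subset pL(\Sigma)p$ be a von Neumann subalgebra with $Q\not\prec_{L(\Sigma)}L(\Sigma_0)$.
Let $x\in pL(\Delta)$, and suppose that for each unitary $u\in Q$ there is a contraction $w\in L(\Sigma)$ with $ux=xw$.
Then $x\in L(\Sigma)$.
\end{Lem}
\begin{proof}
Put $E=E_{L(\Sigma)}$.
Take unitaries $u_n\in Q$ with $\|E_{L(\Sigma_0)}(au_nb)\|_2\to0$ for all $a,b\in L(\Sigma)$.
For $g,h\in\Delta\setminus\Sigma$, the set $\{s\in\Sigma: gsh\in\Sigma\}$ is empty or a coset of $\Sigma\cap g^{-1}\Sigma g$.
It is thus contained in $s_1\Sigma_0s_2$ for some $s_1,s_2\in\Sigma$, and so $\|E(\lambda_gu_n\lambda_h)\|_2\to0$.

Put $y=x-E(x)$.
Approximating first $y^*$ and then $y$ in $\|\cdot\|_2$ by linear combinations of such $\lambda_g$, we get $\|E(y^*u_ny)\|_2\to0$.
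Choose contractions $w_n\in L(\Sigma)$ with $u_nx=xw_n$. Then $u_ny=yw_n$, and hence
\[\|y\|_2^2=\tau\bigl((yw_n)^*u_ny\bigr)=\tau\bigl(w_n^*E(y^*u_ny)\bigr)\longrightarrow0.\qedhere\]
\end{proof}

\section{Examples of Amenable Twins}\label{sec:Ex}

In this section we develop the rearrangement argument and prove Theorem \ref{Int:met}.

\begin{Def}
Let $O$ be a nonempty compact $G$-space.
A compact metric $G$-space $X$ is an {\it $O$-compactification with remainder $C$} if the following hold.
\begin{enumerate}[\upshape (1)]
\item $C$ is a nonempty closed set of $G$-fixed points, and $X\setminus C$ is dense in $X$.
\item $X\setminus C$ is the disjoint union of a sequence of compact open invariant sets, called {\it pieces}, each homeomorphic to $O$ as a $G$-space.
\item The diameters of the pieces tend to $0$.
\end{enumerate}
\end{Def}

The next lemma is an equivariant form of the classical back-and-forth argument for compactifications of $\N$; compare \cite{Pel65}.

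\begin{Lem}\label{Lem:match}
Two $O$-compactifications with homeomorphic remainders are homeomorphic as $G$-spaces.
\end{Lem}
\begin{proof}
Let $X$ and $X'$ be the two spaces, and let $h\colon C\to C'$ be a homeomorphism of the remainders.
We note two facts, which hold in both spaces.
First, the distance from the $n$th piece to $C$ tends to $0$, because the compact set $\{x:d(x,C)\geq\epsilon\}$ is covered by finitely many pieces.
Second, each neighborhood of a point $c\in C$ contains infinitely many pieces.
This follows from (1) and (3), since a finite union of pieces is closed and misses $c$.

We now pair the pieces of $X$ with those of $X'$.
At an odd step $n$, let $\Omega_n$ be the first unused piece of $X$, and let $c_n$ be a point of $C$ nearest to it.
Choose an unused piece $\Omega_n'$ of $X'$ inside the ball $B(h(c_n),1/n)$.
At an even step, do the same with the roles of $X$ and $X'$ exchanged.
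Each piece is used exactly once, and we obtain points $c_n\in C$ and numbers $\epsilon_n\to0$ with
\[\Omega_n\subset B(c_n,\epsilon_n),\qquad\Omega_n'\subset B(h(c_n),\epsilon_n).\]

Define $f\colon X\to X'$ to be $h$ on $C$ and any equivariant homeomorphism $\Omega_n\to\Omega_n'$ on $\Omega_n$.
Then $f$ is an equivariant bijection, and it is continuous at each point outside $C$.
If points $x_k\in\Omega_{n_k}$ converge to $c\in C$, then $n_k\to\infty$.
Hence $c_{n_k}\to c$, and so $f(x_k)\to h(c)$.
Thus $f$ is continuous, and it is a homeomorphism by compactness.
\end{proof}

The masses of the pieces play no role in Lemma \ref{Lem:match}.
They do control the invariant functions on an infinite product.

\begin{Lem}\label{Lem:atoms}
For each $n$, let a compact group $K_n$ act continuously on a compact space $X_n$, preserving a probability measure.
Assume that the open orbits cover $X_n$ up to a null set.
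Let $\mathcal{O}_n$ be the countable probability space of open orbits, and let $m_n$ be the largest mass of such an orbit.
If $G$ is a dense subgroup of $\prod_nK_n$, then
\[L^\infty\Bigl(\prod_nX_n\Bigr)^G=L^\infty\Bigl(\prod_n\mathcal{O}_n\Bigr).\]
This algebra is atomic if $\sum_n(1-m_n)<\infty$, and it is diffuse if $\prod_nm_n=0$.
\end{Lem}
\begin{proof}
The representation of $\prod_nK_n$ on $L^2(\prod_nX_n)$ is continuous, so it has the same invariant vectors as $G$.
The projection onto these vectors is the tensor product of the averages over the $K_n$. This gives the equality.
If $\sum_n(1-m_n)<\infty$, then by the Borel--Cantelli lemma almost every point of $\prod_n\mathcal{O}_n$ eventually agrees with one fixed sequence.
So the measure is carried by a countable set.
If $\prod_nm_n=0$, then every point is null.
\end{proof}

\begin{Thm}\label{Thm:met}
There are infinite metabelian groups $P_\sigma$, indexed by $\sigma\in\{0,1,2\}^{\N}$, with the following properties.
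\begin{enumerate}[\upshape (1)]
\item Any two of them are twins.
\item The center of $L(P_\sigma)$ is atomic for $\sigma\in\{0,1\}^{\N}$ and diffuse for $\sigma=(2,2,\dots)$.
\item For distinct $\sigma,\sigma'\in\{0,1\}^{\N}$, no isomorphism $L(P_\sigma)\to L(P_{\sigma'})$ preserves the canonical traces.
\end{enumerate}
\end{Thm}
\begin{proof}
For a prime $p$, consider the compact rings
\[R=\F_p[[t]],\qquad S=\F_p+t^2R.\]
We claim that the compact groups $R^\times=\F_p^\times\times(1+tR)$ and $S^\times=\F_p^\times\times(1+t^2R)$ are isomorphic.
Since $(1+x)^p=1+x^p$, the abelian pro-$p$ groups $1+tR$ and $1+t^2R$ are torsion-free, and in each of them the $p$th powers have infinite index.
Their duals are therefore countable divisible $p$-groups of infinite rank.
Such a group is a countably infinite direct sum of Pr\"ufer groups, which proves the claim.

Put $K_p=S^\times$ and fix a topological isomorphism $\alpha\colon K_p\to R^\times$.
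We define three profinite modules over $K_p$:
\begin{itemize}
\item $X_p^0=R$, where $k\in K_p$ acts as multiplication by $\alpha(k)$;
\item $X_p^1=S$, where $k$ acts as multiplication by $k$;
\item $X_p^2=R$, where $k$ acts as multiplication by $k$.
\end{itemize}
In each of them the nonzero orbits are free and open.
The $t$-adic valuation is constant on an orbit, and only finitely many orbits have a given valuation.
Hence all three are $K_p$-compactifications with remainder $\{0\}$.

Multiplication by an element of valuation $m$ scales Haar measure by $p^{-m}$, and $S$ has index $p$ in $R$.
So the masses of the nonzero orbits take the following values:
\[\begin{array}{lll}
X_p^0:&(1-1/p)\,p^{-m},&m=0,1,2,3,\dots,\\[2pt]
X_p^1:&(1-1/p)\,p^{-m},&m=0,2,3,\dots,\\[2pt]
X_p^2:&(1-1/p)\,p^{-m-1},&m=0,1,2,3,\dots.
\end{array}\]

Choose distinct primes $p_n$ with $\sum_n1/p_n<\infty$, and a countable dense subgroup $G$ of the abelian group $\prod_nK_{p_n}$. Put
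\[X_\sigma=\prod_nX_{p_n}^{\sigma_n},\qquad P_\sigma=\widehat{X_\sigma}\rtimes G.\]
Applying Lemma \ref{Lem:match} in each coordinate, we see that the $G$-spaces $X_\sigma$ are all homeomorphic.
Now (1) follows from Lemma \ref{Lem:twin}.

Almost every point of $X_\sigma$ has no zero coordinate, so the action of $G$ is essentially free.
The center of $L(P_\sigma)=L^\infty(X_\sigma)\rtimes G$ is therefore $L^\infty(X_\sigma)^G$, and (2) follows from Lemma \ref{Lem:atoms}.

Finally let $\sigma\in\{0,1\}^{\N}$, and put $\kappa=\prod_n(1-1/p_n)>0$.
The traces of the minimal central projections of $L(P_\sigma)$ are the numbers $\kappa\prod_np_n^{-e_n}$,
where $(e_n)_n$ is a finitely supported sequence of nonnegative integers such that $e_n\neq1$ whenever $\sigma_n=1$.
By unique factorization, $\kappa/p_n$ is one of these numbers if and only if $\sigma_n=0$. This proves (3).
\end{proof}

These groups are not finitely generated.
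For finitely generated examples we use a different mechanism, namely that $\Z$ is isomorphic to its subgroup of index two.

\begin{Prop}\label{Prop:vab}
For each $n$, there are $n$ infinite finitely generated virtually abelian groups which are pairwise twins,
and no two of whose von Neumann algebras admit an isomorphism preserving the canonical traces.
\end{Prop}
\begin{proof}
Let $U=S_3\times\Z$ and $V=(\Z/4\Z)\rtimes\Z$, where $S_3$ is the symmetric group and the generator $t$ of $\Z$ acts on $\Z/4\Z$ by inversion.
Both group algebras are $\ast$-isomorphic to
\[\CC[\Z]\oplus\CC[\Z]\oplus\mathbb{M}_2(\CC[\Z]).\]
For $U$ this holds because $\CC[S_3]=\CC\oplus\CC\oplus\mathbb{M}_2$.
For $V$, conjugation by $t$ fixes two of the four minimal projections of $\CC[\Z/4\Z]$ and exchanges the other two, say $e$ and $f$.
Each fixed projection gives a summand $\CC[\Z]$.
The central projection $e+f$ gives the $2\times2$ matrices over $e\CC[V]e=e\CC[t^2,t^{-2}]\cong\CC[\Z]$.

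The largest abelian direct summand has trace $1/3$ in $L(U)$ and trace $1/2$ in $L(V)$.
The groups $U^j\times V^{n-j}$, $1\leq j\leq n$, are twins by Lemma \ref{Lem:twin} with $G$ trivial.
For them this trace equals $3^{-j}2^{j-n}$, which determines $j$.
\end{proof}

\section{An Application to Property Gamma}\label{sec:Gamma}

A bounded sequence $(x_n)_n$ in a separable ${\rm II}_1$ factor $M$ is {\it central} if $\|x_ny-yx_n\|_2\to0$ for all $y\in M$.
The factor is {\it full} if every central sequence satisfies $\|x_n-\tau(x_n)\|_2\to0$.
It has {\it property Gamma} if it has a central sequence of unitaries of trace zero.

To obtain fullness, we arrange that a property~(T) subgroup has an atomic abelian relative commutant.
This idea is due to Vaes \cite{Vae12}, who applied it to the modules $\F_p^3$ over $\SL_3(\Z)$ in his solution of Effros's problem.
We need modules which in addition absorb a trivial module topologically.

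Let $G_0$ be the group of integer matrices
\[\begin{pmatrix}1&b\\0&A\end{pmatrix},\qquad b\in\Z^3\text{ a row vector},\quad A\in\SL_3(\Z).\]
It is isomorphic to $\Z^3\rtimes\SL_3(\Z)$, so it is ICC and has property~(T) \cite{BHV08}.
For each prime $p$, it acts on $X_p=\Z_p\times\Z_p^3$ by $(c,v)\mapsto(c+bv,Av)$.
Put $Y_p=X_p\times\Z/2\Z$, with the trivial action on the last factor.

\begin{Lem}\label{Lem:padic}
The following hold.
\begin{enumerate}[\upshape (1)]
\item For each prime $p$, the $G_0$-spaces $X_p$ and $Y_p$ are homeomorphic.
\item The algebra $L^\infty(\prod_pX_p)^{G_0}$ is atomic.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Put $O=\Z_p\times(\Z_p^3\setminus p\Z_p^3)$ and $C=\Z_p\times\{0\}$.
The set $O$ is compact, open and invariant, and the points of $C$ are fixed.
The dense set $X_p\setminus C$ is the disjoint union of the sets
\[\Omega_{m,a}=(a,0)+p^mO\qquad(m\geq0,\ a=0,1,\dots,p^m-1).\]
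The map $x\mapsto(a,0)+p^mx$ is an equivariant homeomorphism of $O$ onto $\Omega_{m,a}$, and $\Omega_{m,a}$ has diameter at most $p^{-m}$.
Thus $X_p$ is an $O$-compactification with remainder $C$.
It follows that $Y_p$ is an $O$-compactification with remainder $C\times\Z/2\Z$.
Both remainders are Cantor sets, so Lemma \ref{Lem:match} applies.

(2) Let $K_p$ be the compact group defined like $G_0$, with $\Z_p$ in place of $\Z$.
Since $\SL_3(\Z)\to\SL_3(\Z/n\Z)$ is onto for every $n$, the group $G_0$ is dense in $\prod_pK_p$.
The group $\SL_3(\Z_p)$ is transitive on $\Z_p^3\setminus p\Z_p^3$, and for $v$ in this set, $bv$ runs over all of $\Z_p$ as $b$ runs over $\Z_p^3$.
Hence $O$ is a single $K_p$-orbit, and so is each $\Omega_{m,a}$.
The set $C$ is null and $O$ has mass $1-p^{-3}$.
As $\sum_pp^{-3}<\infty$, the claim follows from Lemma \ref{Lem:atoms}.
\end{proof}

The absorbed copies of $\Z/2\Z$ will form a central sequence.
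To keep the groups ICC, we spread the modules over coset spaces.

\begin{Thm}\label{Thm:Gamma}
There are ICC twins $\Gamma$ and $\Lambda$ such that $L(\Gamma)$ is full and $L(\Lambda)$ has property Gamma.
\end{Thm}
\begin{proof}
Let $G$ be the free product of $G_0$ with the free group on generators $t_p$ indexed by the primes.
Let $r\colon G\to G_0$ be the retraction which kills every $t_p$.
For each prime $p$, put
\[G_p=\langle G_0,\ t_q:q\leq p\rangle,\qquad I_p=G/G_p,\]
and let $o_p\in I_p$ be the trivial coset.
The groups $G_p$ increase to $G$, and each $I_p$ is infinite.
Consider the profinite $G$-modules
\[X=\prod_pX_p^{I_p},\qquad Y=\prod_pY_p^{I_p},\]
where in both cases $(gx)(i)=r(g)\,x(g^{-1}i)$ for $i\in\bigsqcup_pI_p$. Define
\[\Gamma=\widehat{X}\rtimes G,\qquad\Lambda=\widehat{Y}\rtimes G.\]
Using the homeomorphism of Lemma \ref{Lem:padic} (1) in every coordinate, we get a $G$-equivariant homeomorphism $X\to Y$.
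So $\Gamma$ and $\Lambda$ are twins.

Let $ag$ be an element of $\Gamma$ or $\Lambda$, with $a$ in the abelian normal subgroup and $g\in G$.
We regard $a$ as a finitely supported function on $\bigsqcup_pI_p$.
Suppose that $ag$ commutes with a finite index subgroup $H$ of $G_0$. We claim that
\begin{equation}\label{eq:supp}
g=e\quad\text{and}\quad\supp a\subset\{o_p:p\text{ prime}\}.
\end{equation}
Indeed, $g$ commutes with $H$.
A free factor is malnormal, so $g\in G_0$, and then $g=e$ because $G_0$ is ICC.
Hence $H$ fixes $a$ and preserves the finite set $\supp a$.
Since $G_p$ is also a free factor of $G$, it acts freely on $I_p\setminus\{o_p\}$, and so does its infinite subgroup $H$.
This proves (\ref{eq:supp}).

An element with a finite conjugacy class satisfies (\ref{eq:supp}), and so do all its conjugates.
Since $G$ moves every $o_p$, its support is empty. Thus $\Gamma$ and $\Lambda$ are ICC.

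Let $z_p\in\widehat{Y}$ be the character of order two which reads the $\Z/2\Z$-coordinate at $o_p$.
It commutes with $\widehat{Y}$ and with $G_p$.
Hence each element of $\Lambda$ commutes with all but finitely many $z_p$.
The unitaries $\lambda_{z_p}$ have trace zero, so $L(\Lambda)$ has property Gamma.

It remains to prove that $L(\Gamma)$ is full. By (\ref{eq:supp}) and Remark \ref{Rem:comm},
\[D:=L(G_0)'\cap L(\Gamma)=L^\infty\Bigl(\prod_pX_p\Bigr)^{G_0},\]
where $X_p$ stands for the coordinate at $o_p$.
By Lemma \ref{Lem:padic} (2), $D$ is abelian and atomic. Its unit ball is therefore compact for $\|\cdot\|_2$.

Let $(x_n)_n$ be a central sequence in the unit ball of $L(\Gamma)$.
The vectors $x_n\in\ell^2(\Gamma)$ are asymptotically invariant under conjugation by $G_0$, and $E_D$ is the projection onto the invariant vectors.
So property~(T) gives $\|x_n-E_D(x_n)\|_2\to0$.
By compactness, every subsequence of $(x_n)_n$ has a further subsequence converging in $\|\cdot\|_2$ to an element of $D$.
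This limit commutes with $L(\Gamma)$, so it is a scalar.
Consequently $\|x_n-\tau(x_n)\|_2\to0$.
\end{proof}

\begin{Rem}
Identify the two reduced \Cs -algebras as in the proof.
The symmetries $\lambda_{z_p}$ asymptotically commute in norm with every element of this common algebra, and they have trace $0$ for the canonical trace of $\Lambda$.
As a function on $X_p$, however, $z_p$ is constant on the piece $O$.
For the canonical trace of $\Gamma$, it thus agrees with a scalar outside a projection of trace $p^{-3}$.
\end{Rem}

\section{A Rigidity Property of Wreath Products}\label{sec:wr}

Theorem \ref{Thm:met} (3) and Proposition \ref{Prop:vab} only exclude isomorphisms which preserve the traces.
Here we turn this into non-isomorphism of factors, by showing that certain wreath product factors remember their base together with its trace.
Recovering the base of a generalized Bernoulli action from a point stabilizer is an idea of Popa and Vaes \cite{PV08}.
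Our argument follows their scheme, with Theorem \ref{Thm:IPV} as the main input.

Fix an infinite torsion-free hyperbolic group $G$ with property~(T), for example a torsion-free cocompact lattice in ${\rm Sp}(2,1)$.
Every non-elementary torsion-free hyperbolic group contains a malnormal free subgroup of rank two \cite[Theorem C]{Kap99}.
Fix such a subgroup $H\subset G$.
It has infinite index, since $G$ has property~(T).
Put $I=G/H$, and let $o\in I$ be the trivial coset.
Malnormality says that a nontrivial element of $G$ fixes at most one point of $I$.

In the next two lemmas, $P$ is a nontrivial amenable group and $M=L(P\wr_IG)$.
We identify $P$ with its copy at $o$.

\begin{Lem}\label{Lem:basic}
The following hold.
\begin{enumerate}[\upshape (1)]
\item $L(H)'\cap M=L(P)$, $L(H)'\cap L(G)=\CC$ and $L(G)'\cap M=\CC$. In particular $P\wr_IG$ is ICC.
\item The triples $H\subset G\subset P\wr_IG$ and $\{e\}\subset H\subset G$ satisfy the assumption on the groups in Lemma \ref{Lem:mix}.
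\end{enumerate}
\end{Lem}
\begin{proof}
(1) Suppose that $ag$, with $a\in P^{(I)}$ and $g\in G$, commutes with a finite index subgroup of $H$.
Then so does $g$. Malnormality gives $g\in H$, and $g=e$ because $H$ is ICC.
Since $H$ acts freely on $I\setminus\{o\}$, it follows that $\supp a\subset\{o\}$.
If $a$ even commutes with a finite index subgroup of $G$, then $a=e$, since $I$ is infinite and transitive.
As $P$ commutes with $H$, all claims follow from Remark \ref{Rem:comm}.

(2) For the second triple this is malnormality.
For the first, it suffices to consider $G\cap aGa^{-1}$ with $e\neq a\in P^{(I)}$.
This group fixes $a$, so it preserves $\supp a$.
If the support is one point, the group lies in a conjugate of $H$.
Otherwise it acts faithfully on the finite set $\supp a$, so it is finite and hence trivial.
\end{proof}

\begin{Lem}\label{Lem:locate}
Let $p\in L(H)$ be a nonzero projection, and let $Q\subset pMp$ be a ${\rm II}_1$ subfactor.
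\begin{enumerate}[\upshape (1)]
\item If $Q$ has property~{\rm (T)} and $Q'\cap pMp=\CC p$, then $u^*Qu\subset pL(G)p$ for some unitary $u\in pMp$.
\item If $Q\subset pL(G)p$ and $Q'\cap pL(G)p=\CC p\neq Q'\cap pMp$, then $u^*Qu\subset pL(H)p$ for some unitary $u\in pL(G)p$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The maps $\Theta_\rho$ preserve $pMp$.
By property~(T), they converge to the identity in $\|\cdot\|_2$ uniformly on the unit ball of $Q$ \cite[Section 4]{Pop06a}.
So Theorem \ref{Thm:IPV} applies with $k=2$.

Its first alternative fails because $Q$ is diffuse.
Since $H$ acts freely on $I\setminus\{o\}$, we have
\[P^{(I)}\rtimes H\cong P\times(P^{(J)}\wr H),\]
where $J$ is the set of $H$-orbits in $I\setminus\{o\}$ and the wreath product on the right is the ordinary one.
The Haagerup property is stable under ordinary wreath products \cite{CSV12}, so this group has it.
Every point stabilizer is conjugate to $H$, and $Q\subset\widetilde{Q}$. Thus Remark \ref{Rem:TH} excludes the second alternative.

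So the third alternative holds.
The algebra $\widetilde{Q}$ is a ${\rm II}_1$ factor, because it contains $Q$ and $Q'\cap pMp=\CC p$.
Now apply Lemma \ref{Lem:patch} to $\widetilde{Q}$.

(2) If $Q\not\prec_{L(G)}L(H)$, then Lemma \ref{Lem:mix} gives $Q'\cap pMp\subset L(G)$, contrary to the assumption.
So there are $q$, $r$, $\psi\colon qQq\to rL(H)r$ and $v\in qL(G)r$ as in Theorem \ref{Thm:int} (1).
The projection $vv^*$ lies in $(qQq)'\cap qL(G)q=\CC q$, so $vv^*=q$.
The projection $v^*v$ commutes with the diffuse algebra $\psi(qQq)$.
By Lemma \ref{Lem:mix} for $\{e\}\subset H\subset G$, it lies in $L(H)$.
Hence $v^*Qv=v^*v\,\psi(qQq)\subset L(H)$, and Lemma \ref{Lem:patch} applies.
\end{proof}

\begin{Prop}\label{Prop:base}
Let $P_1$ and $P_2$ be nontrivial amenable groups.
If $L(P_1\wr_IG)$ and $L(P_2\wr_IG)$ are stably isomorphic, then there is an isomorphism $L(P_1)\to L(P_2)$ preserving the canonical traces.
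\end{Prop}
\begin{proof}
Put $M_j=L(P_j\wr_IG)$.
After exchanging the indices if necessary, there is an isomorphism $\theta\colon M_1\to pM_2p$ for a nonzero projection $p$.
We may take $p\in L(H)$, since $L(H)$ has projections of every trace.

By Lemmas \ref{Lem:basic} (1) and \ref{Lem:locate} (1), after a unitary conjugation we have $\theta(L(G))\subset pL(G)p$.
Put $Q=\theta^{-1}(pL(G)p)$. This is an irreducible property~(T) subfactor of $M_1$ which contains $L(G)$.
By Lemma \ref{Lem:locate} (1) again, $u^*Qu\subset L(G)$ for a unitary $u\in M_1$.
In particular $u^*L(G)u\subset L(G)$.
Since $L(G)\not\prec_{L(G)}L(H)$ by Remark \ref{Rem:TH}, Lemma \ref{Lem:mix} gives $u\in L(G)$.
Therefore $Q=L(G)$, that is,
\[\theta(L(G))=pL(G)p.\]

Now $\theta(L(H))$ is irreducible in $pL(G)p$, and its relative commutant in $pM_2p$ is $\theta(L(P_1))\neq\CC p$.
By Lemma \ref{Lem:locate} (2), after conjugating by a unitary of $pL(G)p$ we also have $\theta(L(H))\subset pL(H)p$.
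The same lemma applies to $N=\theta^{-1}(pL(H)p)$, whose relative commutant in $M_1$ is $\theta^{-1}(L(P_2)p)$.
It gives a unitary $w\in L(G)$ with $w^*Nw\subset L(H)$.
Since $L(H)\subset N$, Lemma \ref{Lem:mix} for $\{e\}\subset H\subset G$ shows that $w\in L(H)$. Hence
\[\theta(L(H))=pL(H)p.\]

Taking relative commutants, we get $\theta(L(P_1))=L(P_2)p$.
For $b\in L(P_2)$ we have $\tau(bp)=\tau(b)\tau(p)$.
So $b\mapsto bp$ is an isomorphism of $L(P_2)$ onto $L(P_2)p$ which preserves the normalized traces.
The map $\theta$ preserves them too, being an isomorphism of ${\rm II}_1$ factors.
\end{proof}

\begin{Thm}\label{Thm:many}
There are families of ICC groups of the following two kinds,
in which any two members are twins and no two members have stably isomorphic factors.
\begin{enumerate}[\upshape (1)]
\item A family of continuum many countable groups.
\item For each $n$, a family of $n$ finitely generated groups.
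\end{enumerate}
\end{Thm}
\begin{proof}
We take the groups $P\wr_IG$.
For (1), let $P$ run over the groups $P_\sigma$, $\sigma\in\{0,1\}^{\N}$, of Theorem \ref{Thm:met}.
For (2), let $P$ run over the groups of Proposition \ref{Prop:vab}; then $P\wr_IG$ is generated by the finitely generated groups $P$ and $G$.
In both cases the groups are twins by Lemma \ref{Lem:twin} and ICC by Lemma \ref{Lem:basic}.
Their factors are distinguished by Proposition \ref{Prop:base}.
\end{proof}

The simplest pair obtained in this way is
\[(S_3\times\Z)\wr_IG\qquad\text{and}\qquad((\Z/4\Z)\rtimes\Z)\wr_IG.\]

\section{A Rigidity Theorem for Groups with the Haagerup Property}\label{sec:T}

By the preceding results, an invariant of $L(\Gamma)$ need not be an invariant of $\Cr(\Gamma)$.
For the Haagerup property one therefore needs obstructions which are visible in the \Cs -algebra itself.

Following Dong \cite{Don11}, a unital \Cs -algebra $A$ has the {\it Haagerup property} for a faithful trace $\tau$ if the identity is a pointwise $L^2$-limit of
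unital completely positive maps $\Phi\colon A\to A$ which satisfy $\tau\circ\Phi\leq\tau$ and are compact on $L^2(A,\tau)$.
Contractive completely positive maps may be used instead of unital ones \cite[Section 2]{Suz13}.
The existence of such a trace is the most obvious candidate for an invariant detecting the Haagerup property of a group.
Suzuki suspected that it does not do so \cite[Section 7]{Suz13}, and we first confirm this.

\begin{Prop}\label{Prop:H}
The algebra $\Cr(\Z^2\rtimes\SL_2(\Z))$ has the Haagerup property for some faithful trace.
\end{Prop}
\begin{proof}
Write the algebra as $A=C(\mathbb{T}^2)\rtimes_r\Sigma$ with $\Sigma=\SL_2(\Z)$.
Let $u_g$ be the canonical unitaries, and let $E\colon A\to C(\mathbb{T}^2)$ be the canonical expectation.
The torsion points of $\mathbb{T}^2$ form a countable dense union of finite orbits.
Choose an invariant probability measure $\mu$ which is carried by them and charges each of them.
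Then $\tau_\mu=\mu\circ E$ is a faithful trace.

Take a finite invariant set $F$ of torsion points, a number $\epsilon>0$, and a positive definite function $\phi\in c_0(\Sigma)$ with $\phi(e)=1$.
For $x\in F$, choose continuous functions $0\leq f_x\leq1$ with disjoint supports such that
$f_x(x)=1$ and $\int f_x^2\,d\mu\leq(1+\epsilon)\mu(\{x\})$. Define
\[\Phi(fu_g)=\frac{\phi(g)}{1+\epsilon}\sum_{x\in F}f(x)\,f_xu_gf_{g^{-1}x}.\]
Up to the factor $(1+\epsilon)^{-1}$, this is the composition of three contractive completely positive maps:
\begin{itemize}
\item the $\ast$-homomorphism $fu_g\mapsto\sum_{x\in F}f(x)e_{x,g^{-1}x}\otimes\lambda_g$ from $A$ to $\mathbb{M}_{|F|}\otimes\Cr(\Sigma)$;
\item the multiplier of $\phi$ on the second tensor factor;
\item the map $e_{x,y}\otimes\lambda_g\mapsto f_xu_gf_y$, given by the row contraction $(f_x)_{x\in F}$.
\end{itemize}
For positive $a\in A$ we have
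\[\tau_\mu(\Phi(a))=\frac1{1+\epsilon}\sum_{x\in F}E(a)(x)\int f_x^2\,d\mu\leq\tau_\mu(a).\]
So $\Phi$ is a contraction on $L^2(A,\tau_\mu)=\bigoplus_gL^2(\mu)u_g$, and the same is true with $\phi$ replaced by $1$.
It follows that $\Phi$ acts on the summand $L^2(\mu)u_g$ with rank at most $|F|$ and norm at most $|\phi(g)|$. Hence it is compact.

Finally, $\Phi(fu_g)=hu_g$, where $\|h\|\leq\|f\|$ and $h=(1+\epsilon)^{-1}\phi(g)f$ on $F$.
Since $\Sigma$ has the Haagerup property, we can let $\phi\to1$ pointwise, $\epsilon\to0$ and $\mu(F)\to1$.
Then $\Phi$ converges to the identity pointwise in $L^2$.
\end{proof}

Our obstruction uses a further feature of group algebras: the multipliers converge to the identity pointwise in norm.
This allows us to run Popa's deformation/rigidity argument from \cite{Pop06a} uniformly under central projections of arbitrarily small trace.

Recall from \cite{LN09} that a unital inclusion $B\subset A$ has {\it relative property~(T)} if for each $\epsilon>0$ there are a finite set $F\subset A$ and $\delta>0$ with the following property.
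In any Hilbert $A$-bimodule, a unit vector $\eta$ with $\|a\eta-\eta a\|<\delta$ for all $a\in F$ lies within $\epsilon$ of a $B$-central vector.
When $B=A$, this is {\it property~(T)} of $A$.

\begin{Thm}\label{Thm:T}
Let $\Gamma$ be a group with the Haagerup property, and let $B\subset A\subset\Cr(\Gamma)$ be unital inclusions of \Cs -algebras.
Assume that $B\subset A$ has relative property~{\rm (T)}, and that $A$ is generated by unitaries normalizing $B$.
Then $B$ is finite dimensional.
In particular, every unital \Cs -subalgebra of $\Cr(\Gamma)$ with property~{\rm (T)} is finite dimensional.
\end{Thm}
\begin{proof}
The algebra $A''\subset L(\Gamma)$ has the Haagerup property \cite{Jol02}, and $B''\subset A''$ has relative property~(T) in Popa's sense \cite[Lemma 4.6]{Suz13}.
By Popa's theorem, $B''$ is then a direct sum of matrix algebras; see \cite[Theorem 5.4]{Pop06a} and \cite[Remarks 4.3 and 4.4]{Suz13}.

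Suppose that there are infinitely many summands.
A unitary normalizing $B$ permutes the minimal central projections of $B''$ and preserves their traces.
Only finitely many of them have any given trace.
Adding up those of equal trace, we obtain mutually orthogonal nonzero projections $p_1,p_2,\ldots\in B''$ which commute with $A$.
Let $f_k=p_k/\|p_k\|_2$, regarded as an orthonormal sequence in $\ell^2(\Gamma)$.

Let $\phi\in c_0(\Gamma)$ be positive definite with $\phi(e)=1$, and let $(\pi,H_\pi,\xi)$ be its GNS-triple.
Make $\ell^2(\Gamma)\otimes H_\pi$ a bimodule, with left action $\lambda\otimes\pi$ and with right multiplication on the first factor.
By Fell's absorption principle, both actions extend normally to $L(\Gamma)$.
Put $\eta_k=f_k\otimes\xi$. For a finite sum $a=\sum_ga_g\lambda_g$ we have
\[\|a\eta_k-(af_k)\otimes\xi\|\leq\sum_g|a_g|\,\|\pi(g)\xi-\xi\|.\]
For arbitrary $a\in\Cr(\Gamma)$ the left side is at most $2\|a\|$.
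For $a\in A$ we have $(af_k)\otimes\xi=\eta_ka$, because $p_k$ commutes with $a$.
Approximating $a$ in norm by finite sums, we conclude that
\[\sup_k\|a\eta_k-\eta_ka\|\longrightarrow0\qquad(a\in A)\]
as $\phi\to1$ pointwise.

We can therefore fix $\phi$ so that every $\eta_k$ lies within $1/4$ of a $B$-central vector.
By normality such a vector commutes with $p_k$. Since $\eta_kp_k=\eta_k$, we get
\[\|p_k\eta_k-\eta_k\|=\|p_k\eta_k-\eta_kp_k\|\leq1/2\]
for all $k$. On the other hand, with $\zeta=\delta_e\otimes\xi$ we have $\eta_k=\zeta p_k/\|p_k\|_2$, and so
\[\|p_k\eta_k\|^2=\frac{\langle p_k\zeta p_k,\zeta\rangle}{\|p_k\|_2^2}=\sum_{g\in\Gamma}\phi(g)\,|f_k(g)|^2.\]
The right side tends to $0$, because $\phi\in c_0(\Gamma)$ and the unit vectors $f_k$ tend to $0$ pointwise.
This is a contradiction.
\end{proof}

\begin{Cor}\label{Cor:T}
Let $\Gamma$ have the Haagerup property, and let $N$ be a normal subgroup of $\Lambda$ such that $(\Lambda,N)$ has relative property~{\rm (T)}.
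For any homomorphism $\pi$ from $\Lambda$ to the unitary group of $\Cr(\Gamma)$, the linear span of $\pi(N)$ is finite dimensional.
In particular, if $N$ is infinite, then $\Cr(\Lambda)$ does not embed into $\Cr(\Gamma)$.
\end{Cor}
\begin{proof}
Let $A$ and $B$ be the \Cs -algebras generated by $\pi(\Lambda)$ and $\pi(N)$.
On any Hilbert $A$-bimodule, $\Lambda$ acts by conjugation, and the $N$-invariant vectors are $B$-central.
Hence $B\subset A$ has relative property~(T) (see \cite{LN09}), and Theorem \ref{Thm:T} applies.
For a possibly non-unital embedding $\theta$, use $\pi(g)=\theta(\lambda_g)+1-\theta(1)$.
\end{proof}

Thus $\Cr(\Z^2\rtimes\SL_2(\Z))$ has the Haagerup property for a faithful trace,
but it does not embed into the reduced \Cs -algebra of any group with the Haagerup property.

\section{Further Questions}\label{sec:Q}

The question which motivated this work is still open in full generality.

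\begin{Ques}[Suzuki \cite{Suz13}]
Suppose that $\Cr(\Gamma)\cong\Cr(\Lambda)$ and that $\Gamma$ has the Haagerup property. Must $\Lambda$ have it?
\end{Ques}

Our examples do not decide this.
The groups in Theorems \ref{Int:Gamma} and \ref{Int:many} contain infinite property~(T) subgroups, and those in Theorem \ref{Int:met} are amenable.
They do show that a positive answer cannot be obtained by reconstructing $L(\Gamma)$ from $\Cr(\Gamma)$.
In a counterexample, both groups would have infinite amenable radical.
Moreover, by Corollary \ref{Cor:T}, no subgroup of $\Lambda$ could have an infinite normal subgroup with relative property~(T).

\begin{Ques}
Does $\Cr(\Gamma)$ determine $L(\Gamma)$ when $\Gamma$ is torsion-free? What if $\Gamma$ is finitely presented, or has property~(T)?
\end{Ques}

Each of our constructions changes the traces of projections coming from finite subgroups.
A torsion-free example would need a different mechanism.

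\end{document}
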